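\documentclass[10pt]{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\cc{\mathbb{C}}
\def\pp{\mathbb{P}}
\def\vv{\mathbb{V}}
\def\ee{\mathbb{E}}
\def\LL{\mathbb{L}}
\def\TT{\mathbb{T}}
\def\jj{\mathcal{J}}
\def\nn{\mathfrak{n}}

\newcommand{\pair}[1]{\langle#1\rangle}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\numberwithin{equation}{section}

\begin{document}

\title[Heights of normal functions]{Polynomial bounds for the height pairing of normal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

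\begin{abstract}
We give a lower bound for the height of a normal function on a hyperbolic complex algebraic curve $S$, for variations of Hodge structure with arbitrary Hodge numbers. A non-zero height is at least $\nn^{-\kappa}$, where $\nn$ is essentially the area of $S$ divided by its systole, and $\kappa$ depends only on the rank of the variation. We also bound by $\nn^{\kappa}$ the torsion in the cohomology of the variation and the orders of the component groups at the boundary of $S$. These estimates come from one theorem: the ring generated by the monodromy of a polarized integral variation has a basis whose Hodge norms are polynomial in $\nn$.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

A normal function $\nu$ on a complex algebraic curve $S$ determines a hermitian line bundle on $S$, the biextension bundle of R.~Hain \cite{hainbiext}. By a theorem of D.~Lear \cite{lear}, a power of it extends with continuous metric over the compactification $\overline{S}$. D.~Holmes and R.~de Jong \cite{hdj} described this extension for jacobians in terms of the non-archimedean N\'eron pairing, and deduced a case of Hain's conjecture that the height jump is effective. P.~Brosnan and G.~Pearlstein \cite{bp} proved the conjecture in general.

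The degree of the Lear extension is a non-negative rational number $h(\nu)$, the \emph{height} of $\nu$. For a section of an abelian scheme it is a N\'eron-Tate height. For the normal function of a family of primitive cycles it is, up to sign, the geometric height of A.~Beilinson \cite{beil}. Its non-negativity is the source of the slope inequalities discussed in \cite{hainnormal}. Each boundary point contributes a fraction to $h(\nu)$, and these fractions may nearly cancel. One would like to know how large their denominators can be, and how small a non-zero height can be.

For abelian varieties much is known. Over number fields there are the polynomial estimates of D.~Masser \cite{masser} and of Masser and G.~W\"ustholz \cite{mw}. Over complex function fields, M.~Hindry and J.~Silverman \cite{hs} proved Lang's lower bound for elliptic curves. Recently N.~Looper and J.~W.~Yap \cite{ly} proved the Lang-Silverman conjecture and the uniform boundedness of torsion in every dimension, and Z.~Gao and K.~Gu \cite{gg} made these results explicit. The proofs use sections of ample line bundles on the abelian variety. An intermediate jacobian usually has no ample line bundle.

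For general Hodge numbers the basic tool is the Schwarz lemma, as used by P.~Deligne \cite{de}. It bounds the monodromy along a loop by the exponential of the length of the loop. Deligne concluded that only finitely many rational local systems of given rank on a given curve underlie a polarized integral variation. P.~Engel and S.~Tayou \cite{et} made this uniform in families, for $\qq$-anisotropic monodromy. The loops needed to generate $\pi_1(S)$ can have length comparable to the area of $S$, even when $S$ has no short geodesics. The bounds that come directly from the Schwarz lemma are therefore exponential in the area. \\

In this paper we prove polynomial bounds, with no assumption on the Hodge numbers, the monodromy group, or the discriminant of the polarization. Theorem \ref{height} is a lower bound for non-zero heights. Theorem \ref{torsion} bounds torsion and component groups; the latter bound is a weak form of Szpiro's inequality for variations of Hodge structure.

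Our results fall short of a Lang-Silverman theorem for normal functions. The bounds depend on the number of singular fibers and on the length of the shortest closed geodesic of $S$, and we have not been able to remove either dependence. For abelian varieties the height bounds of \cite{ly} and \cite{gg} are stronger than ours. For families over $\overline{\qq}(t)$ the geodesic can be traded for the arithmetic height of the singular points, see Corollary \ref{cycles}.

The proof follows the shape of a flat lattice as the Hodge metric varies. Suppose that at one point of $S$ there is a large gap between two successive minima. We show that closing this gap takes an amount of Dirichlet energy that grows like a power of the gap, while the available energy is proportional to the area of $S$. A very large gap therefore persists, and the short vectors span a local subsystem. We apply this to the ring generated by the monodromy, in which no proper local subsystem contains the identity.

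The reduction theory that we use is due to U.~Stuhler \cite{stuhler} and D.~Grayson \cite{gr}, with a parameter as in J.~Arthur's truncation \cite{arthur}. The use of small powers of covolumes to control a moving lattice goes back to A.~Eskin, G.~Margulis and S.~Mozes \cite{emm}.

\section{Statement of the main results} \label{section:results}

Let $S$ be a smooth connected complex algebraic curve with Euler characteristic $\chi<0$, and let $j \colon S \to \overline{S}$ be its smooth compactification. We give $S$ its complete metric of curvature $-1$. Let $\ell$ be the length of a shortest closed geodesic, and put
\[ \nn = \nn(S) = 2\,|\chi| \max(1,\ell^{-1}) \, . \]
Let $S_0$ be the compact surface obtained from $S$ by cutting off each cusp along the horocycle of length one. It is a deformation retract of $S$.

By a \emph{variation} on $S$ we mean a variation of Hodge structure on a local system $\vv$ of free abelian groups of finite rank, with a polarization $Q \colon \vv \times \vv \to \zz$. We write $C$ for the Weil operator, and choose signs so that the Hodge metric on $\vv_\rr$ is $\pair{u,v}=Q(Cu,v)$.

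Suppose that $\vv$ has weight $-1$. A \emph{normal function} is a holomorphic horizontal section $\nu$ of the family of intermediate jacobians $\jj(\vv)=\vv_\rr/\vv$. Locally $\nu$ lifts to a smooth section $\beta$ of $\vv_\rr$, and the derivative $\alpha$ of $\beta$ is a closed $\vv_\rr$-valued $1$-form on all of $S$. We put
\begin{equation} \label{defheight}
h(\nu) = \int_S Q(\alpha \wedge \alpha) = \int_S |\alpha|^2 \in [0,\infty] \, .
\end{equation}
The second equality is recalled in Section \ref{section:height}. The integrand is the first Chern form of the biextension bundle \cite{hainnormal}. If $\nu$ is admissible, then $h(\nu)$ is finite and is the degree of the Lear extension \cite{pp}. The height vanishes precisely when $\nu$ is locally constant.

\begin{thm} \label{height}
For each $r$ there is a constant $\kappa=\kappa(r)$ with the following property. Let $\vv$ be a variation of weight $-1$ and rank $r$ on $S$, and let $\nu$ be a normal function of $\vv$ which is not locally constant. Then
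\[ h(\nu) \geq \nn^{-\kappa} \, . \]
\end{thm}

In the next theorem the weight is arbitrary. For $s \in \overline{S} \setminus S$ let $\gamma_s$ be the local monodromy on a nearby fiber $V$ of $\vv$, and let $\Phi_s$ be the torsion subgroup of $V/(\gamma_s-1)V$. For a family of abelian varieties this is the component group of the N\'eron model, and it controls the denominators of the local N\'eron pairing at $s$. For intermediate jacobians see \cite{ggk}.

\begin{thm} \label{torsion}
For each $r$ there is a constant $\kappa=\kappa(r)$ such that the following holds for all variations $\vv,\vv'$ of rank $r$ on $S$.
\begin{itemize}
\item[(a)] The torsion subgroup of $\mathrm{H}^1(S,\vv)$ has order at most $\nn^\kappa$.
\item[(b)] For each $s \in \overline{S} \setminus S$ the group $\Phi_s$ has order at most $\nn^\kappa$.
\item[(c)] If the local systems $\vv/N\vv$ and $\vv'/N\vv'$ are isomorphic for some integer $N>\nn^\kappa$, then the local systems $\vv_\qq$ and $\vv'_\qq$ are isomorphic.
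\end{itemize}
\end{thm}

If $\vv$ has weight $-1$ and no fixed part, the group in (a) is the group of torsion normal functions. Polynomial growth in (a) and (b) cannot be avoided. Indeed, the modular curve $Y_1(N)$ has $\nn=O(N^2)$, and its universal elliptic curve has a section of order $N$ and a fiber with $N$ components.

Both theorems rest on the following result. For $z \in S$ we call the image of the group ring $\zz[\pi_1(S,z)]$ in $\End(\vv_z)$ the \emph{monodromy ring} at $z$.

\begin{thm} \label{ring}
For each $r$ there is a constant $\kappa=\kappa(r)$ with the following property. Let $\vv$ be a variation of rank $r$ on $S$, and let $z \in S_0$. Then the monodromy ring at $z$ has a $\zz$-basis of operators of norm at most $\nn^\kappa$ for the Hodge metric at $z$.
\end{thm}

We finish with an application to algebraic cycles. Let $a_1,\ldots,a_n$ be distinct algebraic numbers of absolute logarithmic Weil height at most $H$, with $n \geq 2$. Put $S=\pp^1 \setminus \{a_1,\ldots,a_n,\infty\}$. Let $f \colon X \to S$ be a smooth projective morphism over $\overline{\qq}$ of relative dimension $2p-1$. We assume that the fibers have Betti number $b_{2p-3}=0$, as is the case for complete intersections and for simply connected threefolds. Let $Z$ be a cycle of codimension $p$ on $X$ whose class in the integral cohomology of each fiber is zero. It has an Abel-Jacobi class in $\mathrm{H}^1(\pp^1,j_*\mathrm{R}^{2p-1}f_*\qq_l(p))$. The cup square of this class is a rational number $\pair{Z,Z}$, Beilinson's geometric height \cite{beil}.

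\begin{cor} \label{cycles}
If the Abel-Jacobi class of $Z$ is non-zero, then
\[ |\pair{Z,Z}| \geq \big(n(H+2)\big)^{-\kappa} \, , \]
where $\kappa$ depends only on the middle Betti number of the fibers.
\end{cor}

Sections \ref{section:hodge} and \ref{section:lattices} contain preliminaries on the Hodge metric and on euclidean lattices. The main estimate is in Section \ref{section:gaps}. We prove Theorems \ref{ring}, \ref{torsion} and \ref{height} in Sections \ref{section:ring}, \ref{section:torsion} and \ref{section:height}, and Corollary \ref{cycles} in Section \ref{section:line}.

Throughout, the constants $c_i$ and those implied by $O(\cdot)$ depend only on the ranks involved. We write $x \ll y$ if $|x| \leq \nn^\kappa y$ for some $\kappa$ depending only on these ranks. Since $\nn \geq 2$, the relation $x=O(y)$ implies $x \ll y$. The symbol $\|\cdot\|$ denotes the $L^2$-norm on $S$.

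\section{Hodge metric} \label{section:hodge}

By a \emph{Hodge bundle} on $S$ we mean a finite orthogonal direct sum $W$ of real polarized variations of Hodge structure, possibly of different weights, with its Hodge metric and its flat connection $\nabla^0$. Let $n$ be the rank of $W$. Write $\nabla^0=D+\psi$, where $D$ preserves the metric and $\psi$ is a $1$-form with values in symmetric endomorphisms. The $(1,0)$-part $\theta$ of $\psi$ is the Higgs field. It maps the component of type $(p,q)$ to the component of type $(p-1,q+1)$.

We use three standard facts, see \cite{gs}, \cite{schmid} and \cite{de}.
\begin{itemize}
\item[(H1)] The Higgs field is holomorphic. In particular $\psi$ has divergence zero with respect to $D$.
\item[(H2)] The norm of $\psi$, for the Hodge metric and the hyperbolic metric, is bounded on $S$ by a constant depending only on $n$. This is the Schwarz lemma for period maps.
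\item[(H3)] The monodromy representation of a variation is semisimple over $\qq$.
\end{itemize}

For the application to normal functions we allow a perturbation of the connection. Let $\nabla=\nabla^0+A$ be a second flat connection on $W$, where $A$ is a smooth $1$-form with values in $\End(W)$. The forms $\psi$ and $A$ act on exterior powers of $W$ as derivations.

\begin{lem} \label{convex}
Let $w$ be a non-zero local $\nabla$-flat section of $\wedge^k W$, and put
\[ \xi = -\pair{\psi w,w}/|w|^2 \, . \]
Then $|\xi|=O(1)$ and $|\dv \xi|=O(1+|A|)$. Moreover, with $c_1=1/(4n^4)$ we have
\[ \big| d\log|w| - \xi \big| \leq n|A| \, , \qquad \dv \xi \geq c_1|\xi|^2 - n^2|A|^2 \, . \]
\end{lem}
\begin{proof}
Put $v=w/|w|$, and let $\perp$ denote orthogonal projection away from $v$. From $Dw=-\psi w-Aw$ we get
\[ d\log|w| = \xi - \pair{Av,v} \, , \qquad Dv = -(\psi v)^\perp-(Av)^\perp \, . \]
By (H1) and the symmetry of $\psi$,
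\begin{equation} \label{divergence}
\dv \xi = -2\pair{\psi v,Dv} = 2|(\psi v)^\perp|^2 + 2\pair{(\psi v)^\perp,Av} \geq |(\psi v)^\perp|^2 - |Av|^2 \, .
\end{equation}
We have $|Av| \leq n|A|$. In view of (H2), it remains to prove that $|\xi| \leq 2n^2|(\psi v)^\perp|$.

We work at one point. In each summand of $W_\cc$ list the non-zero Hodge components in order of increasing $p$, and let $P$ act on the $i$-th component as multiplication by $i$. Then $P$ is hermitian and $[P,\theta]=-\theta$. On $\wedge^k W_\cc$ the norm of $P$ is at most $n^2$. Let $\psi_1,\psi_2$ be the values of $\psi$ on an oriented orthonormal basis of the tangent plane. The operator $\vartheta=\psi_1-i\psi_2$ is a value of $\theta$. Put $\lambda=\pair{\vartheta v,v}$. Since $v$ is real we have
\[ |\lambda|=|\xi| \, , \qquad |(\vartheta-\lambda)v| = |(\vartheta^*-\overline{\lambda})v| = |(\psi v)^\perp| \, . \]
The required inequality now follows from
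\[ -\lambda = \pair{[P,\vartheta-\lambda]v,v} = \pair{(\vartheta-\lambda)v,Pv} - \pair{Pv,(\vartheta^*-\overline{\lambda})v} \, . \qedhere \]
\end{proof}

For $A=0$, formula (\ref{divergence}) is the familiar subharmonicity of $\log|w|$, which holds for any harmonic metric. The term $c_1|\xi|^2$ comes from the Hodge grading, and it is what makes our bounds polynomial.

We also fix some notation concerning the geometry of $S$. Put $\rho=\min(1,\ell)/10$. A homotopically non-trivial loop through a point of $S_0$ has length at least $\ell$ if it is hyperbolic, and at least $2\operatorname{arcsinh}(1/2)>0.9$ if it is parabolic. Hence the discs of radius $4\rho$ around points of $S_0$ are embedded. We say that $A$ is \emph{$\kappa$-small} if $\|A\| \leq \nn^{-\kappa}$ and if $|A| \leq 1$ at all points within distance $\rho$ of $S_0$.

\section{Gaps in a euclidean lattice} \label{section:lattices}

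Let $L$ be a euclidean lattice of rank $m$. All sublattices in this section are primitive. For a sublattice $T$ let $b(T)$ be the logarithm of its covolume, with $b(0)=0$. For $T' \subsetneq T$ put
\[ \mu(T/T') = \frac{b(T)-b(T')}{\rk T-\rk T'} \, . \]
There are only finitely many sublattices with $b(T)$ below a given bound. If $T \vee U$ denotes the saturation of $T+U$, then
\begin{equation} \label{submodular}
b(T \cap U) + b(T \vee U) \leq b(T)+b(U) \, ,
\end{equation}
see \cite[Section 1]{gr}. For $T \neq 0,L$ we define the \emph{gap} of $T$ to be
\begin{equation} \label{gap}
G(T) = \min_{T' \subsetneq T \subsetneq T''} \frac{\mu(T''/T)-\mu(T/T')}{\rk T''-\rk T'} \, .
\end{equation}
The sublattices with positive gap are the members of the canonical filtration of Stuhler and Grayson. The denominator in (\ref{gap}) is chosen so that part (b) of the next lemma holds.

\begin{lem} \label{neighbours}
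Assume that $G(T)>0$.
\begin{itemize}
\item[(a)] No other sublattice of the same rank has positive gap.
\item[(b)] Let $(T',T'')$ attain the minimum in \textup{(\ref{gap})}. Then $G(T') \geq G(T)$ unless $T'=0$, and $G(T'') \geq G(T)$ unless $T''=L$.
\end{itemize}
\end{lem}
\begin{proof}
Put $t=G(T)$. For $y \in \rr$ consider the function
\[ f_y(U)=b(U)-t(\rk U)^2-y\rk U \]
on sublattices. For $U' \subsetneq U \subsetneq U''$, the inequalities $f_y(U') \geq f_y(U)$ and $f_y(U'') \geq f_y(U)$ together say that
\begin{equation} \label{slopes}
\mu(U/U')-t(\rk U+\rk U') \leq y \leq \mu(U''/U)-t(\rk U''+\rk U) \, .
\end{equation}
Thus $G(U) \geq t$ if and only if, for some $y$, the function $f_y$ is minimal at $U$ among the sublattices comparable with $U$. Choose such a $y$ for $U=T$, and write $f=f_y$. For any $U$, inequality (\ref{submodular}) and the convexity of the square give
\[ f(U) \geq f(U \cap T)+f(U \vee T)-f(T) \geq f(T) \, . \]
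So $f$ attains its global minimum at $T$.

If $U \neq T$ has the same rank as $T$, the first inequality is strict because $t>0$. Then $b(U)>b(T)$, and (a) follows by symmetry. For a minimizing pair $(T',T'')$ both inequalities in (\ref{slopes}) are equalities. Hence $f$ attains its global minimum at $T'$ and $T''$ as well, which proves (b).
\end{proof}

\begin{lem} \label{minima}
Let $\lambda_1 \leq \cdots \leq \lambda_m$ be the successive minima of $L$, and assume that $\lambda_{k+1} \geq 2m\lambda_k$. Let $T$ be the sublattice of rank $k$ containing all vectors shorter than $\lambda_{k+1}$. Then $G(T) \geq \frac{1}{m}\log(\lambda_{k+1}/\lambda_k)-O(1)$.
\end{lem}
\begin{proof}
Every quotient of $T$ is spanned over $\qq$ by lattice vectors of length at most $\lambda_k$. So $\mu(T/T') \leq \log \lambda_k$ by Hadamard's inequality. A non-zero vector of $L/T$ of length $x$ has a lift to $L$ of length at most $x+m\lambda_k$, and hence $x \geq \lambda_{k+1}/2$. Minkowski's theorem gives $\mu(T''/T) \geq \log\lambda_{k+1}-O(1)$.
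\end{proof}

\section{Persistence of large gaps} \label{section:gaps}

Let $W$ be a Hodge bundle of rank $n$ and let $\nabla=\nabla^0+A$ be a flat connection on it. Let $\LL \subset W$ be a $\nabla$-flat local system of discrete subgroups, of rank $m \leq n$. Each fiber of $\LL$ is a euclidean lattice.

\begin{prop} \label{persistence}
There is a constant $\kappa=\kappa(n)$ with the following property. Assume that $A$ is $\kappa$-small. Let $z \in S_0$, and let $T \subset \LL_z$ be a primitive sublattice with $G(T)>\kappa\log\nn$. Then $T$ is stable under $\pi_1(S,z)$.
\end{prop}
\begin{proof}
For $0<k<m$ let $\Omega_k \subset S$ be the open set where the fiber of $\LL$ has a sublattice of rank $k$ with positive gap. By Lemma \ref{neighbours}(a) these sublattices form a local system $\TT_k$ on $\Omega_k$. Let $G_k$ be its gap, and let $\xi_k$ be the $1$-form that Lemma \ref{convex} attaches to a local generator of $\wedge^k\TT_k$. We extend $G_k$ and $\xi_k$ by zero outside $\Omega_k$. Let $\xi_m$ be the form attached in the same way to $\LL$.

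For any local flat sublattice $U$, Lemma \ref{convex} gives $|db(U)|=O(1+|A|)$. The function $G_k$ is obtained from bounded linear combinations of such functions by taking minima and maxima. Hence it is locally Lipschitz on $S$, and $|dG_k|=O(1+|A|)$.

Put $a=c_1/(4n^2)$. Let $B>1$ be a number to be chosen later, and assume that $B\|A\| \leq 1$. None of the constants below depends on $B$. We define bounded functions
\[ u_k = \min(e^{aG_k},B) \, , \qquad F=\sum_{0<k<m} u_k|\xi_k| \, . \]

We first bound $du_k$ in terms of $F$. Almost everywhere on the set where $u_k$ equals $1$ or $B$ we have $du_k=0$. Consider another point, at which $G_k$ is differentiable, and choose a pair $(T',T'')$ that attains the minimum in (\ref{gap}) there. The corresponding quotient in (\ref{gap}) is a smooth function which touches $G_k$ from above, so the two have the same differential. Its coefficients are at most $1$ in absolute value. Therefore
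\[ |dG_k| \leq |db(T')|+|db(\TT_k)|+|db(T'')| \, . \]
By Lemma \ref{neighbours}(b), each of $T'$ and $T''$ is zero, or the whole fiber, or the fiber of some $\TT_i$ with $u_i \geq u_k$. We conclude from Lemma \ref{convex} that almost everywhere
\begin{equation} \label{gradient}
|du_k| \leq a\big(F+B|\xi_m|+3nB|A|\big) \, .
\end{equation}

Next we integrate by parts. If a bounded, locally Lipschitz $1$-form on $S$ has integrable divergence, then the divergence has integral zero, since the horocycles around a cusp become arbitrarily short. For $\xi_m$ this gives $c_1\|\xi_m\|^2 \leq n^2\|A\|^2$. So (\ref{gradient}) implies
\begin{equation} \label{energy}
\|du_k\| \leq a(\|F\|+c_2) \, .
\end{equation}
Now take the form $(u_k^2-1)\xi_k$. It is locally Lipschitz on $S$. Indeed, $u_k^2-1$ vanishes outside $\Omega_k$, and on $\Omega_k$ the derivative of $\xi_k$ is bounded in terms of $\psi$, its covariant derivative, and $A$. Lemma \ref{convex} gives
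\[ c_1\int_S (u_k^2-1)|\xi_k|^2 \leq n^2B^2\|A\|^2 + 2\int_S |du_k|\,u_k|\xi_k| \, . \]
Since $|\xi_k|=O(1)$ and $S$ has area $2\pi|\chi|$, it follows that
\[ c_1\|u_k\xi_k\|^2 \leq c_3|\chi|+2a(\|F\|+c_2)\|F\| \, . \]
We have $\|F\|^2 \leq n^2\max_k\|u_k\xi_k\|^2$. By the choice of $a$ we obtain
\[ \|F\|^2 \leq c_4|\chi|+\tfrac{1}{2}(\|F\|+c_2)\|F\| \, . \]
Hence $\|F\|^2=O(|\chi|)$, and (\ref{energy}) yields
\begin{equation} \label{dirichlet}
\|du_k\|^2=O(|\chi|) \, .
\end{equation}

Finally we pass from (\ref{dirichlet}) to a pointwise bound. Choose a maximal $\rho$-separated subset $\{z_i\}$ of $S_0$. It has $O(|\chi|\rho^{-2}) \ll 1$ elements, and the discs $D_i$ of radius $\rho$ around the $z_i$ cover $S_0$. If $D_i$ meets $D_{i'}$, both lie in the embedded disc of radius $3\rho$ around $z_i$. By the Poincar\'e inequality on that disc, the mean values of $u_k$ on $D_i$ and $D_{i'}$ differ by $O(\|du_k\|)$. As $S_0$ is connected, any two of these mean values differ by $\ll 1$. On each $D_i$ we have $|A| \leq 1$, so the oscillation of $\log u_k$ is $O(1)$. Since $u_k \geq 1$, there is a constant $\kappa_0$, independent of $B$, such that
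\[ \max_{S_0} u_k \leq \nn^{\kappa_0}\min_{S_0} u_k \, . \]

Take $B=\nn^{\kappa_0+1}$ and $\kappa=(\kappa_0+1)/a$. If $A$ is $\kappa$-small then indeed $B\|A\| \leq 1$. Let $T$ be as in the statement, and let $k$ be its rank. Then $u_k(z)=B$, so $u_k>1$ on all of $S_0$. Thus $S_0 \subset \Omega_k$, and $T$ is a fiber of the local system $\TT_k$ on $S_0$. As $\pi_1(S_0,z)=\pi_1(S,z)$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{ring}} \label{section:ring}

Theorem \ref{ring} is the case $W=\vv_\rr$, $A=0$ of the following result.

\begin{prop} \label{ringgeneral}
There is a constant $\kappa=\kappa(r)$ with the following property. Let $W$ be a Hodge bundle of rank $r$, let $\nabla=\nabla^0+A$ be a flat connection with $A$ a $\kappa$-small form, and let $\ee \subset W$ be a $\nabla$-flat local system of lattices of full rank. Then for each $z \in S_0$ the monodromy ring $R \subset \End(\ee_z)$ has a $\zz$-basis of elements of norm $\ll 1$.
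\end{prop}
\begin{proof}
Consider the bundle $\Hom(W_z,W)$ with the Hilbert-Schmidt metric, where $W_z$ is regarded as a fixed euclidean space. An orthonormal basis of $W_z$ identifies it with $W^{\oplus r}$. So it is a Hodge bundle, and $A$ acts on it with the same operator norm as on $W$. The monodromy of $\nabla$ acts on the fiber $\End(W_z)$ by left multiplication. Hence $R$ is the fiber at $z$ of a $\nabla$-flat local system $\LL$ of discrete subgroups. We choose $\kappa$ so that Proposition \ref{persistence} applies to $\LL$.

Let $\lambda_1 \leq \cdots \leq \lambda_m$ be the successive minima of $R$. The identity has length $\sqrt{r}$, so $\lambda_1 \leq \sqrt{r}$. Let $k$ be an index with $\lambda_{k+1}>\sqrt{r}$ and $\lambda_{k+1} \geq 2m\lambda_k$, and let $T$ be the sublattice in Lemma \ref{minima}. It contains the identity. If it were stable under monodromy it would be a left ideal, and hence equal to $R$, which it is not. So $G(T)=O(\log\nn)$ by Proposition \ref{persistence}, and $\lambda_{k+1} \ll \lambda_k$ by Lemma \ref{minima}.

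It follows that $\lambda_{k+1} \ll \max(1,\lambda_k)$ for every $k$, and therefore $\lambda_m \ll 1$. A lattice of rank $m$ has a basis of vectors of length at most $m\lambda_m$.
\end{proof}

\section{Proof of Theorem \ref{torsion}} \label{section:torsion}

Fix $z \in S_0$, and write $\Gamma=\pi_1(S,z)$ and $V=\vv_z$. Let $R$ be the monodromy ring of a direct sum of variations. By (H3) the algebra $R_\qq$ is semisimple, so the form $(x,y) \mapsto \tr(xy)$ on it is non-degenerate. This form takes integer values on $R$, and these values are $\ll 1$ on elements of norm $\ll 1$.

Take in particular the monodromy ring $R$ of $\vv \oplus \zz$. For $y \in R$ let $\deg y$ be the integer by which $y$ acts on the summand $\zz$. Let $e \in R_\qq$ be the central idempotent that projects onto the $\Gamma$-invariants.

\begin{lem} \label{idempotent}
Let $y_1,\ldots,y_m \in R$ have norm $\ll 1$ and span $R_\qq$. Then there are integers $\delta \geq 1$ and $m_i$, all $\ll 1$, such that $\delta e=\sum m_iy_i$.
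\end{lem}
\begin{proof}
We may assume that the $y_i$ form a basis of $R_\qq$. The coordinates $x_i$ of $e$ are the unique solution of the equations $\sum_i x_i\tr(y_iy_k)=\tr(ey_k)$. The right hand side is $\deg y_k$ times the rank of the invariants. All coefficients are therefore integers $\ll 1$, and we apply Cramer's rule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
(a) By Proposition \ref{ringgeneral} and Lemma \ref{idempotent} there is an integer $1 \leq \delta \ll 1$ with $\delta e \in R$. A torsion class in $\mathrm{H}^1(S,\vv)=\mathrm{H}^1(\Gamma,V)$ is represented by a cocycle $\gamma \mapsto (\gamma-1)u$, where $u \in V_\qq$ is invariant modulo $V$. Then $(y-\deg y)u \in V$ for every $y \in R$. Taking $y=\delta e$ shows that $v=\delta u-\delta eu$ lies in $V$. Since $(\gamma-1)v=\delta(\gamma-1)u$, the class is killed by $\delta$. The torsion subgroup is a subquotient of $(\qq/\zz)^r$, so its order is at most $\delta^r$.

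(b) Choose $z$ on the horocycle of length one around $s$, and let $R$ now be the monodromy ring of $\vv$. Let $y_1,\ldots,y_m$ be a basis as in Theorem \ref{ring}. By (H2) the element $x=\gamma_s-1$ has norm $O(1)$. As $R_\qq$ is semisimple, the equation $xyx=x$ has a solution $y \in R_\qq$. This equation is equivalent to the system
\[ \tr(xyxy_k)=\tr(xy_k) \qquad (1 \leq k \leq m) \, , \]
which is linear in the coordinates of $y$ and has integer coefficients $\ll 1$. Cramer's rule for a maximal non-zero minor gives $y \in R$ and an integer $1 \leq \delta \ll 1$ with $xyx=\delta x$. Now $\Phi_s=(V \cap xV_\qq)/xV$. If $v=xu$ lies in $V$, then $\delta v=xyv$ lies in $xV$. So $\Phi_s$ is killed by $\delta$, and has order at most $\delta^r$.

(c) We use the trace argument of Faltings, as in \cite{de}. Choose a basis of norm $\ll 1$ of the monodromy ring of $\vv \oplus \vv'$. The traces of a basis element on $\vv_z$ and on $\vv'_z$ are integers $\ll 1$, and they are congruent modulo $N$. If $\kappa$ is large enough they are equal. The two representations then have the same character, and by (H3) they are isomorphic over $\qq$.
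\end{proof}

\section{Proof of Theorem \ref{height}} \label{section:height}

Let $\vv$ have weight $-1$, and let $\nu$, $\beta$ and $\alpha=\nabla^0\beta$ be as in Section \ref{section:results}. Since $\nu$ is holomorphic, $\alpha^{0,1}$ has values in $F^0$. Since $\nu$ is horizontal, $\alpha^{1,0}$ has values in $F^{-1}$. These two forms are conjugate, so $\alpha^{1,0}$ has values in the Hodge component of type $(-1,0)$. In a local coordinate $x+iy$ and a flat frame this gives
\begin{equation} \label{CR}
\partial_y\beta+C\,\partial_x\beta=0 \, ,
\end{equation}
which implies the second equality in (\ref{defheight}). We may assume that $\epsilon=\|\alpha\|$ is finite. By hypothesis it is positive, and $h(\nu)=\epsilon^2$.

\begin{lem} \label{pointwise}
At all points within distance $\rho$ of $S_0$ we have $|\alpha| \ll \epsilon$.
\end{lem}
\begin{proof}
On the disc of radius $\rho$ around such a point, choose a flat frame of $\vv_\rr$ which is orthonormal at the center. By (H2), the Hodge metric is comparable to the constant metric in this frame, and the matrix of $C$ and its first derivatives are $O(1)$. We have $C^2=-1$, so (\ref{CR}) is a linear Cauchy-Riemann system with uniformly Lipschitz coefficients. The interior elliptic estimate \cite[Appendix B]{ms}, applied to $\beta$ minus its mean value, gives $|\alpha|=O(\rho^{-1}\epsilon)$ at the center.
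\end{proof}

\begin{lem} \label{isotropic}
The class of $\alpha$ in $\mathrm{H}^1(S,\vv_\rr)$ does not come from a local subsystem $\TT \subset \vv$ on which $Q$ vanishes.
\end{lem}
\begin{proof}
By Zucker's theorem \cite{zu}, the $L^2$-cohomology of $\vv_\rr$ is the cohomology of $j_*\vv_\rr$ on $\overline{S}$, and the cup product is given by integration. So $\alpha$ defines a class in $\mathrm{H}^1(\overline{S},j_*\vv_\rr)$ whose cup square for $Q$ is $\epsilon^2>0$. This group injects into $\mathrm{H}^1(S,\vv_\rr)$. By (H3) there is a flat projector $\pi$ of $\vv_\rr$ onto $\TT_\rr$. A class coming from $\TT_\rr$ is fixed by $\pi$. As $Q(\pi u,\pi v)=0$ for all $u,v$, its cup square is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Let $\eta>0$, and give $W=\vv_\rr \oplus \rr$ the metric $|(u,t)|^2=|u|^2+\eta^2t^2$. This is a Hodge bundle. The lattices
\[ \ee=\{(v-t\beta,t) : v \in \vv, \ t \in \zz\} \subset W \]
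do not depend on the local lift $\beta$. They are flat for $\nabla^0+A$, where $A(u,t)=(t\alpha,0)$. The local system $\ee$ is an extension of $\zz$ by $\vv$, whose class in $\mathrm{H}^1(S,\vv_\rr)$ is that of $\alpha$ up to sign. We have $|A|=|\alpha|/\eta$. By Lemma \ref{pointwise} we can choose $\eta \ll \epsilon$ so that Proposition \ref{ringgeneral} applies to $\ee$.

Fix $z \in S_0$. Let $R$ be the monodromy ring of $\ee$ at $z$, with a basis $x_1,\ldots,x_m$ of norm $\ll 1$. Each $x \in R$ preserves $V$, and acts on $\ee_z/V=\zz$ by an integer $\deg x$. Passing to the graded pieces maps $R$ onto the monodromy ring of $\vv \oplus \zz$, and does not increase norms. By Lemma \ref{idempotent} there are $x \in R$ of norm $\ll 1$ and an integer $\delta \geq 1$ such that $x$ acts on $V \oplus \zz$ as $\delta e$.

Let $\sigma=(0,1) \in W_z$, a vector of length $\eta$. Then $\sigma-\beta(z)$ lies in $\ee_z$, and hence so does
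\[ w=x(\sigma-\beta(z))=x\sigma-\delta e\beta(z) \, . \]
The image of $w$ in $\zz$ is $\delta$. Thus the cocycle $\gamma \mapsto (\gamma-1)w$ represents $\delta$ times the class of $\ee$.

Let $I \subset R$ be the kernel of $\deg$, and put $T=Iw$. This is a $\Gamma$-stable subgroup of $V$, and it contains the values of the cocycle. The ideal $I$ is spanned over $\zz$ by the elements $x_i-\deg x_i$, and it kills the invariant vector $e\beta(z)$. So $T$ is generated by the lattice vectors
\[ v_i=(x_i-\deg x_i)\,x\sigma \, , \qquad |v_i| \ll \eta \ll \epsilon \, . \]
By Lemma \ref{isotropic}, some $Q(v_i,v_k)$ is non-zero. It is an integer, and therefore
\[ 1 \leq |Q(v_i,v_k)| \leq |v_i|\,|v_k| \ll \epsilon^2=h(\nu) \, . \qedhere \]
\end{proof}

\section{Families over the projective line} \label{section:line}

For a punctured projective line the number $\nn$ can be bounded in terms of the punctures. Let $a_1,\ldots,a_n \in \cc$ be distinct, let $S=\pp^1 \setminus \{a_1,\ldots,a_n,\infty\}$, and put
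\[ \Theta=\max_{i \neq k,\ i \neq k'} \log\frac{|a_i-a_k|}{|a_i-a_{k'}|} \geq 0 \, . \]

\begin{lem} \label{systole}
We have $\nn(S) \leq c\,n(1+\Theta)$ for an absolute constant $c$.
\end{lem}
\begin{proof}
We have $|\chi|=n-1$, and may assume $\ell<1$. A shortest closed geodesic is then simple. By the collar theorem \cite[Chapter 4]{buser} it is the core of an annulus whose modulus is at least an absolute constant times $\ell^{-1}$. Each complementary component of the annulus contains at least two punctures. So the bounded one contains two points $a_i,a_{k'}$, and the other one contains $\infty$ and some $a_k$. By Teichm\"uller's theorem on extremal ring domains \cite[Chapter III]{ahlfors}, the modulus is at most
\[ \frac{1}{2\pi}\log\left(16+16\,\frac{|a_i-a_k|}{|a_i-a_{k'}|}\right) \, . \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cycles}]
Each ratio $(a_i-a_k)/(a_i-a_{k'})$ has Weil height at most $4H+2$. Hence the average of $\Theta$ over the complex embeddings of $\qq(a_1,\ldots,a_n)$ is at most $n^3(4H+2)$. Choose an embedding of $\overline{\qq}$ into $\cc$ for which $\Theta$ is at most this average. For the resulting complex curve, Lemma \ref{systole} gives $\nn=O(n^4(H+2))$.

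Since $b_{2p-3}=0$, the middle cohomology of the fibers is primitive. So $\mathrm{R}^{2p-1}f_*\zz(p)$ modulo torsion is a variation of weight $-1$, polarized by the cup product up to sign. The cycle $Z$ defines an admissible normal function $\nu$. Under the comparison between singular and $l$-adic cohomology, the class of $\nu$ corresponds to the Abel-Jacobi class of $Z$. Hence $\nu$ is not locally constant. As in the proof of Lemma \ref{isotropic}, its height is the cup square of its class, so that $h(\nu)=|\pair{Z,Z}|$. We conclude by Theorem \ref{height}.
\end{proof}

\begin{remark}
The orders of the groups in Theorem \ref{torsion} can be read off from \'etale cohomology. The same choice of embedding therefore bounds them by $(n(H+2))^\kappa$ for the variation above.
\end{remark}

\end{document}
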